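\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}
\newcommand{\qed}{\hfill\vrule height6pt width6pt depth0pt \medskip}
\title{Shortest paths in the Tower of Hanoi graph\\ with any number of pegs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We study shortest paths in the Tower of Hanoi graph with $p$ pegs, for
every $p$. We determine the least possible distance between two
states, given the number of discs in which they differ and bounds on
the number of pegs these discs occupy in each state. The case of two
perfect states is the Frame--Stewart conjecture of 1941, previously
known only for $p\le4$. Another case is a conjecture of Grosu. The
proof rests on a rule for splitting a sequence of moves into several
sequences, with each disc taking part in exactly two. As applications,
for each fixed $p\ge4$ we approximate the distance between arbitrary
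states within a constant factor in polynomial time, show that Romik's
finite-state machine for three pegs has no analogue, and find the
order of magnitude of the average distance.
\end{abstract}

\subsection*{1. Introduction}

In the \emph{Tower of Hanoi} puzzle, $n$ discs of distinct sizes are
distributed among $p$ pegs. They are moved one at a time from the top
of one pile to the top of another, and a disc may never cover a
smaller one. The $p^n$ states of the puzzle are the vertices of the
\emph{Hanoi graph} $H_p^n$, whose edges are the moves. A state is
\emph{perfect} if all its discs lie on one peg. The basic problem is
to find the distance $d_p(x,y)$ between two states $x$ and $y$.

For three pegs this problem is solved. Two perfect states are at
distance $2^n-1$. For arbitrary states (the ``p2'' problem), Hinz
\cite{hinz} showed that one need only compare two candidate paths, in
which the largest disc that has to move does so once and twice,
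respectively. Romik \cite{romik} constructed a finite-state machine
that chooses between them after reading, asymptotically, $63/38$ discs
on average. Equipped with counters, it computes $d_3(x,y)$, and it
recovers the known asymptotic average distance
$\frac{466}{885}\cdot2^n$ (see \cite{hinzschief}). Hinz and Holz auf
der Heide \cite{holz} extended the machine to Sierpi\'nski graphs of
every base $p$, but for $p\ge4$ these differ from the Hanoi graphs.

With more pegs, much less is known. A shortest path may have to move
the largest disc $p-1$ times \cite{aumann}, and even the distance
between two perfect states has remained undetermined. In 1941, Frame
\cite{frame} and Stewart \cite{stewart} described paths between
perfect states, of a length that we denote by $\Phi_p(n)$. The
\emph{Frame--Stewart conjecture} says that these paths are shortest.
Bousch \cite{bousch} proved it for $p=4$. For $p\ge5$, lower bounds
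were obtained by Szegedy \cite{szegedy}, Chen and Shen \cite{chen} and
Grosu \cite{grosu}. With $k=((p-2)!\,n)^{1/(p-2)}$, the best of them,
Grosu's, is of order $k2^k$, whereas $\Phi_p(n)$ is of order
$k^{p-3}2^k$. (A proof for all $p$ was claimed in \cite{demontis}, but
the argument is flawed; see \cite{note}.) These three bounds use
Szegedy's idea of considering all paths that move every disc at least
once. Grosu found the least length of such a path for $p=4$, and
conjectured its value for all $p$.

In this paper we prove a lower bound on $d_p(x,y)$ for every number of
pegs and every pair of states. It depends on the number of discs in
which $x$ and $y$ differ, and on upper bounds $a$ and $b$ for the
number of pegs these discs occupy in $x$ and in $y$. It is attained
for all values of the parameters. The case $a=b=1$ proves the
Frame--Stewart conjecture, and the case of unrestricted $a$ and $b$
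proves Grosu's conjecture.

The bound also lets us carry the questions of \cite{romik} over to
$p\ge4$. We give a polynomial-time algorithm that finds $d_p(x,y)$
within a factor depending only on $p$. We prove that no finite-state
machine decides whether the largest disc moves once. Finally, we show
that the average distance lies between $(\frac12-o(1))\Phi_p(n)$ and
$(3+o(1))\Phi_p(n)$. We do not obtain an efficient \emph{exact}
algorithm for arbitrary pairs of states, nor the analogue of the
constant $\frac{466}{885}$.

Section 2 fixes the notation and recalls the Frame--Stewart numbers.
Section 3 contains the main new idea, a way of splitting a path, and
section 4 deduces the sharp bound from it. The algorithmic questions
are treated in section 5, and random states in section 6.

\subsection*{2. The Hanoi graph and the Frame--Stewart numbers}

Let $p\ge2$. We label the pegs $0,\ldots,p-1$ and number the discs
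$1,\ldots,n$ in order of increasing size. A state is a word
$x=x_n\ldots x_1$, where $x_i$ is the peg of disc $i$. A move of a
disc \emph{involves} two pegs, its source and its target, and it is
permissible exactly when no smaller disc lies on either of them.

A \emph{path} $\gamma$ is a sequence of permissible moves from a given
initial state. It may repeat states, and its length $|\gamma|$ is the
number of moves. Reversing a path gives a path. So does deleting some
of the discs together with their moves.

Following \cite{grosu}, we call a path \emph{essential} if every disc
moves at least once. For $a,b\in\{1,2,\ldots,\infty\}$, a path
\emph{of type $(p,a,b)$} is an essential path on $p$ pegs whose
initial state occupies at most $a$ pegs and whose terminal state
occupies at most $b$ pegs. The empty path with no discs has every
type.

The Frame--Stewart algorithm transfers a tower of $n$ discs by moving
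its $m$ smallest discs to a spare peg, transferring the others without
using that peg, and then moving the $m$ discs on top of them. It moves
the largest disc exactly once. With the best choice of $m$, its length
is
\begin{equation}\label{eq:fs}
\Phi_p(n)=\min_{0\le m<n}\Big(2\Phi_p(m)+\Phi_{p-1}(n-m)\Big)
\qquad(p\ge3,\ n\ge1),
\end{equation}
where $\Phi_p(0)=0$, $\Phi_2(1)=1$ and $\Phi_2(n)=\infty$ for $n\ge2$.

We recall the classical solution of this recursion (see
\cite{frame}, \cite{klavzar}). Let $W_p$ be the multiset of the
numbers $2^{e_1+\cdots+e_{p-2}}$, where $e_1,\ldots,e_{p-2}$ range
over the nonnegative integers. In particular $W_2=\{1\}$. Separating
the cases $e_1>0$ and $e_1=0$ gives
\begin{equation}\label{eq:w}
W_p=2W_p\uplus W_{p-1}\qquad(p\ge3),
\end{equation}
where $2W_p$ is obtained by doubling the value of every member. The
smallest member, $1$, lies in the second part. Hence the sum of the
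$n$ smallest members of $W_p$ satisfies \eqref{eq:fs}, and so it
equals $\Phi_p(n)$.

Exactly $\binom{p-2+k}{k}$ members of $W_p$ are at most $2^k$. Thus,
if $2^k$ is the $n$th smallest member, then for fixed $p\ge3$ and
$n\to\infty$,
\begin{equation}\label{eq:growth}
k=((p-2)!\,n)^{1/(p-2)}+O(1),\qquad \Phi_p(n)=\Theta(k^{p-3}2^k).
\end{equation}

For $T\ge1$, put
$$ g_p(T)=\sum_{w\in W_p}\max(T-w,0). $$
By \eqref{eq:w} we have $g_p(2T)=2g_p(T)+g_{p-1}(2T)$ for $p\ge3$.
Also $g_2(2T)=2T-1=2g_2(T)+1$. Therefore
\begin{equation}\label{eq:g}
g_p(2T)=1+2\sum_{q=2}^{p}g_q(T)\qquad(p\ge2,\ T\ge1).
\end{equation}

Our lower bound will be expressed using the set of integer pairs
$$ \Lambda(p,a,b)=\{(\alpha,\beta):\ 0\le\alpha<a,\ \ 0\le\beta<b,\ \
\alpha+\beta\le p-2\} $$
and the multiset
$$ W_{p,a,b}=\biguplus_{(\alpha,\beta)\in\Lambda(p,a,b)}
W_{p-\alpha-\beta}. $$
For $p\ge3$, let $\Phi_{p,a,b}(n)$ be the sum of the $n$ smallest
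members of $W_{p,a,b}$. Note that $\Phi_{p,1,1}=\Phi_p$.

\subsection*{3. Splitting a path}

From the moves of each disc we shall take an initial portion, its
\emph{head}, and a final portion, its \emph{tail}. The cutting times
will depend on the disc. The heads are then assembled into essential
paths on $p,p-1,p-2,\ldots$ pegs, and so are the tails. Thus every
disc is counted twice, while, with a bounded number of exceptions,
every move is counted at most once.

\paragraph{Theorem 1 - The splitting rule.} Let $p\ge2$ and let
$\gamma$ be a path of type $(p,a,b)$. There are paths
$$ \begin{array}{lll}
\eta_\beta & \textrm{of type }(p-\beta,a,\infty), &
0\le\beta\le\min(b-1,p-2),\\[3pt]
\tau_\alpha & \textrm{of type }(p-\alpha,\infty,b), &
0\le\alpha\le\min(a-1,p-2),
\end{array} $$
such that each disc of $\gamma$ belongs to exactly one $\eta_\beta$
and to exactly one $\tau_\alpha$, and
\begin{equation}\label{eq:split}
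\sum_\beta|\eta_\beta|+\sum_\alpha|\tau_\alpha|\le
|\gamma|+|\Lambda(p,a,b)|.
\end{equation}

\paragraph{Proof.} Let $\gamma$ lead from $x$ to $y$, with its moves
made at times $1,\ldots,|\gamma|$. Write $z_i(t)$ for the peg of disc
$i$ after $t$ moves. Let $s_i\le f_i$ be the times of the first and
last moves of disc $i$. Define the sets of pegs
$$ F(i,t)=\{y_k:\ k<i,\ f_k<t\},\qquad
   U(i,t)=\{x_k:\ k<i,\ s_k>t\}. $$
These are the pegs which at time $t$ hold a disc smaller than $i$ that
has finished moving, or has not yet started, respectively. We shall
use four facts.
\begin{itemize}
\item[(A)] Both sets increase with $i$. As $t$ increases, $F(i,t)$
increases and $U(i,t)$ decreases (all in the weak sense).
\item[(B)] A move of disc $i$ at time $t$ involves no peg of
$F(i,t)\cup U(i,t)$.
\item[(C)] If $f_k<s_j$, then $y_k\ne x_j$.
\item[(D)] Let $k<j$. If $t>f_k$, then $|F(j,t)|>|F(k,f_k)|$. If
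$t<s_k$, then $|U(j,t)|>|U(k,s_k)|$.
\end{itemize}
Facts (A) and (B) are immediate. In (C) we have $k\ne j$. If
$y_k=x_j$, then either $k<j$ and disc $k$ obstructs the first move of
$j$, or $j<k$ and disc $j$ obstructs the last move of $k$. For (D),
the set $F(j,t)$ contains both $F(k,f_k)$ and the peg $y_k$, and
$y_k\notin F(k,f_k)$ by (B). The statement about $U$ follows in the
same way, using the peg $x_k$.

\medskip\noindent\emph{Step 1: labels, heads and tails.} Put
$$ F_i=F(i,s_i),\qquad \beta(i)=|F_i|,\qquad \alpha(i)=|U(i,f_i)|. $$
Every peg on which disc $i$ ever lies is involved in one of its moves.
By (A) and (B), therefore,
\begin{equation}\label{eq:avoid}
z_i(t)\notin F_i\quad\textrm{for all }t.
\end{equation}
In particular $\beta(i)\le p-2$. Also $\beta(i)\le b-1$, since $F_i$
consists of pegs occupied in $y$ and omits $y_i$. Symmetrically,
$\alpha(i)\le\min(a-1,p-2)$. Define the cutting times
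\begin{align*}
u_i&=\max\{s_j:\ j\ge i,\ \beta(j)=\beta(i)\},\\
v_i&=\min\{f_k:\ k\ge i,\ \alpha(k)=\alpha(i)\}.
\end{align*}
The head of disc $i$ consists of its moves at times $\le u_i$, and its
tail consists of its moves at times $\ge v_i$. Both are nonempty,
since $u_i\ge s_i$ and $v_i\le f_i$.

\medskip\noindent\emph{Step 2: $u_i\le v_i$ for every disc $i$.} Let
$j,k\ge i$ satisfy $\beta(j)=\beta(i)$ and $\alpha(k)=\alpha(i)$. We
must show that $s_j\le f_k$. First we have
\begin{equation}\label{eq:meet}
s_j\le f_i\qquad\textrm{and}\qquad s_i\le f_k.
\end{equation}
Indeed, if $s_j>f_i$, then $j>i$, and (D) and (A) give
$\beta(j)>|F(i,f_i)|\ge\beta(i)$. If $f_k<s_i$, then $k>i$, and they
give $\alpha(k)>|U(i,s_i)|\ge\alpha(i)$.

Now suppose that $f_k<s_j$, so that $k\ne j$. If $k<j$, then (D), (A)
and \eqref{eq:meet} give
$$ \beta(j)=|F(j,s_j)|>|F(k,f_k)|\ge|F(i,s_i)|=\beta(i). $$
If $j<k$, they give
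$$ \alpha(k)=|U(k,f_k)|>|U(j,s_j)|\ge|U(i,f_i)|=\alpha(i). $$
In both cases we have a contradiction.

\medskip\noindent\emph{Step 3: at most $|\Lambda(p,a,b)|$ moves lie in
both a head and a tail.} Suppose that such a move is made by disc $i$
at time $t$. By Step 2, $t=u_i=v_i$. So the move is the first move of
some disc and the last move of some disc, which means that
$s_i=f_i=t$. It is thus enough to count the discs that move only once.

For such a disc, $F(i,t)$ and $U(i,t)$ are disjoint by (C), and their
union omits two pegs by (B). Hence
$(\alpha(i),\beta(i))\in\Lambda(p,a,b)$. If two such discs $i<j$ had
the same pair of labels, then \eqref{eq:meet} with $k=j$ would give
$s_i\le f_j=s_j\le f_i=s_i$. The two discs would move at the same
time, which is impossible.

\medskip\noindent\emph{Step 4: assembling the heads.} Fix $\beta$ and
let $C=\{i:\beta(i)=\beta\}$. If $C$ is empty, let $\eta_\beta$ be the
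empty path. Otherwise, each disc $i\in C$ avoids the $\beta$ pegs of
$F_i$. This set may depend on $i$, so we have to rename the pegs. We
first show that
\begin{equation}\label{eq:compat}
z_i(t)\notin F_k\qquad\textrm{whenever }i,k\in C,\ \ i\le k,\ \
0\le t\le u_k.
\end{equation}
Write $u_k=s_m$, where $m\in C$ and $m\ge k$. Since $s_k\le s_m$, fact
(A) gives $F_k\subseteq F_m$. Both sets have $\beta$ elements, so
$F_k=F_m$. If $s_i\le s_m$, the same argument gives $F_i=F_m$, and
\eqref{eq:compat} follows from \eqref{eq:avoid}. If $s_i>s_m$, then
$z_i(t)=x_i$. Every element of $F_k$ has the form $y_h$ with
$f_h<s_k\le s_m<s_i$, so $x_i\notin F_k$ by (C). This proves
\eqref{eq:compat}.

Let $Q$ be a set of $p-\beta$ new pegs. Going through $C$ in
increasing order, choose bijections
$$ \pi_i:\{0,\ldots,p-1\}\setminus F_i\longrightarrow Q $$
so that each agrees with the preceding one wherever both are defined.
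This is possible because an injection from part of a set of size $|Q|$
into $Q$ extends to a bijection. For $i\le k\le j$ in $C$ we have
$u_k\ge u_j$. Hence, if $t\le u_j$, then by \eqref{eq:compat} the peg
$z_i(t)$ lies in the domain of every such $\pi_k$. It follows that
\begin{equation}\label{eq:agree}
\pi_i(z_i(t))=\pi_j(z_i(t))\qquad\textrm{whenever }i,j\in C,\ \
i\le j,\ \ 0\le t\le u_j.
\end{equation}

Define $\eta_\beta$ by placing each disc $i\in C$, at time $t$, on the
peg
$$ \pi_i\big(z_i(\min(t,u_i))\big), $$
and omitting the times at which nothing changes. Its moves correspond
exactly to the moves in the heads of the discs of $C$.

To check that they are permissible, let $j\in C$ move in $\gamma$ from
peg $c$ to peg $c'$ at a time $t\le u_j$, and let $i\in C$ be smaller
than $j$. Then $t\le u_i$, so by \eqref{eq:agree} disc $i$ lies in
$\eta_\beta$ on the peg $\pi_j(z_i(t))$. Since $z_i(t)\ne c,c'$, this
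peg differs from $\pi_j(c)$ and $\pi_j(c')$, as required.

The path $\eta_\beta$ is essential because heads are nonempty. Taking
$t=0$ and $j=\max C$ in \eqref{eq:agree}, we see that each disc $i$
starts on $\pi_j(x_i)$. So the initial state occupies at most $a$
pegs, and $\eta_\beta$ has type $(p-\beta,a,\infty)$.

\medskip\noindent\emph{Step 5: assembling the tails.} Reversing time
interchanges $x$ with $y$, $F$ with $U$, $\beta(i)$ with $\alpha(i)$,
and heads with tails. Apply Step 4 to the reversed path and reverse
the result. This turns the tails of the discs with $\alpha(i)=\alpha$
into a path $\tau_\alpha$ of type $(p-\alpha,\infty,b)$. The left-hand
side of \eqref{eq:split} is now the total size of all heads and tails,
so \eqref{eq:split} follows from Step 3. \qed

For an example, put three discs on peg $0$ of three pegs, and make the
moves
$$ 1:0\to2,\qquad 2:0\to1,\qquad 1:2\to1,\qquad 3:0\to2. $$
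This path has type $(3,1,2)$. All the labels are $0$, except that
$\beta(3)=1$. The path $\eta_0$ consists of the first two moves, the
two-peg path $\eta_1$ of the last move, and $\tau_0$ of the last three
moves. Both sides of \eqref{eq:split} equal $6$.

The use of a pair of labels in Step 3 is in the spirit of Seidenberg's
proof \cite{seidenberg} of the Erd\H os--Szekeres theorem on monotone
subsequences.

\subsection*{4. Shortest paths in $H_p^n$}

We now apply Theorem 1 repeatedly. We have no control over how the
discs are shared among the new paths, so we work with lower bounds
that are affine in the number of discs, one for each power of $2$. A
family of bounds indexed in this way also underlies Bousch's function
$\Psi$ in \cite{bousch}.

\paragraph{Theorem 2 - The sharp lower bound.} Let $p\ge3$, $n\ge1$
and $a,b\in\{1,2,\ldots,\infty\}$. Every path of type $(p,a,b)$ with
$n$ discs has length at least $\Phi_{p,a,b}(n)$. Consequently, if two
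states $x,y$ differ in exactly $n$ discs, and these discs occupy at
most $a$ pegs in $x$ and at most $b$ pegs in $y$, then
$$ d_p(x,y)\ge\Phi_{p,a,b}(n). $$
For all $p,n,a,b$ there are such states in $H_p^n$ for which equality
holds.

\paragraph{Proof.} For $p\ge2$ and $T\ge1$, put
$$ G_{p,a,b}(T)=\sum_{w\in W_{p,a,b}}\max(T-w,0)
=\sum_{(\alpha,\beta)\in\Lambda(p,a,b)}g_{p-\alpha-\beta}(T). $$
We claim that for $T=1,2,4,\ldots$, every path $\gamma$ of type
$(p,a,b)$ with $n$ discs satisfies
\begin{equation}\label{eq:affine}
|\gamma|\ge Tn-G_{p,a,b}(T).
\end{equation}
The proof is by induction on $T$, simultaneously for all $p\ge2$,
$n\ge0$, $a$ and $b$. For $T=1$ the claim reads $|\gamma|\ge n$, which
holds because every disc moves.

Assume the claim for $T$, and apply it to each of the paths given by
Theorem 1. The paths $\eta_\beta$ have $n$ discs altogether, and so do
the paths $\tau_\alpha$. Writing $\Lambda=\Lambda(p,a,b)$, we get
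$$ |\gamma|\ge 2Tn-\sum_\beta G_{p-\beta,a,\infty}(T)
-\sum_\alpha G_{p-\alpha,\infty,b}(T)-|\Lambda|, $$
where $\alpha$ and $\beta$ range as in Theorem 1. By the definition of
$G$,
$$ \sum_\beta G_{p-\beta,a,\infty}(T)
=\sum_{(\alpha,\beta)\in\Lambda}\ \sum_{\delta=0}^{p-2-\alpha-\beta}
g_{p-\beta-\alpha-\delta}(T)
=\sum_{(\alpha,\beta)\in\Lambda}\ \sum_{q=2}^{p-\alpha-\beta}g_q(T). $$
The sum over $\alpha$ has the same value, by the symmetric
computation. Hence, by \eqref{eq:g},
$$ |\gamma|\ge 2Tn-\sum_{(\alpha,\beta)\in\Lambda}
\bigg(1+2\sum_{q=2}^{p-\alpha-\beta}g_q(T)\bigg)
=2Tn-G_{p,a,b}(2T). $$
This completes the induction.

Now let $T$ be the $n$th smallest member of $W_{p,a,b}$, which is a
power of $2$. Then $G_{p,a,b}(T)=Tn-\Phi_{p,a,b}(n)$, so
\eqref{eq:affine} gives $|\gamma|\ge\Phi_{p,a,b}(n)$. The bound on
$d_p(x,y)$ follows by deleting, from a shortest path, the discs on
which $x$ and $y$ agree.

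It remains to show that the bound is attained. By definition, there
are integers $n_{\alpha\beta}\ge0$ with sum $n$ such that
$$ \Phi_{p,a,b}(n)=\sum_{(\alpha,\beta)\in\Lambda}
\Phi_{p-\alpha-\beta}(n_{\alpha\beta}). $$
Divide the discs into towers of $n_{\alpha\beta}$ consecutive discs,
with the disc sizes increasing in the lexicographic order of
$(\alpha,\beta)$. Let tower $(\alpha,\beta)$ lie on peg $\alpha$ in
$x$ and on peg $p-1-\beta>\alpha$ in $y$. Then $x$ and $y$ differ in
every disc, and occupy at most $a$ and $b$ pegs, respectively.

Transfer the towers one at a time, in order of decreasing $\alpha$
and, for equal $\alpha$, of increasing $\beta$. When the turn of tower
$(\alpha,\beta)$ comes, each tower of smaller discs is either still on
a peg $\alpha'<\alpha$, or already on a peg $p-1-\beta'$ with
$\beta'<\beta$. So the pegs $\alpha,\ldots,p-1-\beta$ are available,
and the Frame--Stewart algorithm makes the transfer in
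$\Phi_{p-\alpha-\beta}(n_{\alpha\beta})$ moves. \qed

We single out three cases. The first is the Frame--Stewart conjecture.
The third is the conjecture of Grosu \cite{grosu}, who had noted the
corresponding upper bound.

\paragraph{Theorem 3 - The Frame--Stewart conjecture.} Let $p\ge3$ and
$n\ge1$.
\begin{itemize}
\item[(i)] The distance between two distinct perfect states of $H_p^n$
is $\Phi_p(n)$.
\item[(ii)] The distance from a perfect state to the set of states in
which its peg is empty is $(\Phi_p(n)+1)/2$.
\item[(iii)] The least length of an essential path in $H_p^n$ is $n$
if $n\le p-1$, and $(\Phi_p(n)+2p-1)/4$ if $n\ge p-1$. In all cases it
is at least $\Phi_p(n)/4$.
\end{itemize}

\paragraph{Proof.} By Theorem 2, the three quantities are
$\Phi_{p,1,1}(n)=\Phi_p(n)$, $\Phi_{p,1,\infty}(n)$ and
$\Phi_{p,\infty,\infty}(n)$. For $k\ge0$, the numbers of members not
exceeding $2^k$ in $W_{p,1,\infty}$ and in $W_{p,\infty,\infty}$ are
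$$ \sum_{q=2}^p\binom{q-2+k}{k}=\binom{p-1+k}{k+1},\qquad
\sum_{q=2}^p\binom{q-1+k}{k+1}=\binom{p+k}{k+2}. $$
These are also the numbers of members of $W_p$ not exceeding $2^{k+1}$
and $2^{k+2}$. So if $w_j$ is the $j$th smallest member of $W_p$, the
$j$th smallest members of the two multisets are $\max(1,w_j/2)$ and
$\max(1,w_j/4)$. Now sum over $j\le n$, using $w_1=1$,
$w_2=\cdots=w_{p-1}=2$ and $w_p=4$. \qed

\subsection*{5. Algorithms for arbitrary states}

\subsubsection*{5.1. Approximating the distance}

We first need an upper bound. Let $E_p(n)$ be the largest distance
from a state of $H_p^n$ to a perfect state. Deleting discs shows that
it is nondecreasing in $n$, and it is well known that
$E_3(n)=2^n-1=\Phi_3(n)$ \cite{hinz}.

For $p\ge4$ and $0\le m<n$, call the discs $1,\ldots,m$ small and the
others large. Any state can be gathered on peg $0$ in five stages:
\begin{enumerate}
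\item Gather the small discs on peg $1$.
\item Gather on peg $0$ the large discs that are not on peg $1$,
without using peg $1$.
\item Transfer the small discs to peg $2$.
\item Gather all the large discs on peg $0$, without using peg $2$.
\item Transfer the small discs to peg $0$.
\end{enumerate}
This gives
\begin{equation}\label{eq:e}
E_p(n)\le E_p(m)+2\Phi_p(m)+2E_{p-1}(n-m).
\end{equation}
Take $m$ to be a minimizer in \eqref{eq:fs}. Since
$2^{p-3}+2\le2\cdot2^{p-3}$ for $p\ge4$, induction on $p$ and $n$
yields
\begin{equation}\label{eq:gather}
E_p(n)\le2^{p-3}\Phi_p(n).
\end{equation}

Now let $x,y$ be states of $H_p^n$. For a peg $c$ and $0\le m\le n$,
call $(c,m)$ \emph{admissible} if each disc larger than $m$ lies on
$c$ either in both of $x,y$ or in neither. Every pair $(c,n)$ is
admissible. For an admissible pair, let $x^{c,m}$ and $y^{c,m}$ be the
states, on the other $p-1$ pegs, formed by the discs larger than $m$
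that are not on $c$. Define $D_3=d_3$, and for $p\ge4$,
$$ D_p(x,y)=\min_{(c,m)\textrm{ admissible}}
\Big(\Phi_p(m)+D_{p-1}(x^{c,m},y^{c,m})\Big). $$

\paragraph{Theorem 4.} For fixed $p\ge3$, the number $D_p(x,y)$ can be
computed with $O(n^{p-2})$ arithmetic operations on integers of $O(n)$
bits, and
$$ \tfrac14D_p(x,y)\le d_p(x,y)\le2^{p-2}D_p(x,y). $$

\paragraph{Proof.} We use induction on $p$. For $p=3$ the inequalities
are trivial, and the algorithm of \cite{romik} computes $d_3$ with
$O(n)$ operations. For $p\ge4$ there are at most $p(n+1)$ recursive
calls, which gives the running time.

Given an admissible pair $(c,m)$, we can gather the $m$ smallest discs
on $c$, pass from $x^{c,m}$ to $y^{c,m}$ on the other pegs, and then
distribute the $m$ discs as in $y$. By \eqref{eq:gather},
$$ d_p(x,y)\le2^{p-2}\Phi_p(m)+d_{p-1}(x^{c,m},y^{c,m}), $$
and the upper bound follows by induction.

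For the lower bound, take a shortest path from $x$ to $y$, and let $m$
be maximal such that all the discs $1,\ldots,m$ move. If $m=n$, let
$c$ be any peg. Otherwise disc $m+1$ stays on some peg $c$, and no
move of a larger disc involves $c$. In both cases $(c,m)$ is
admissible, and the moves of the discs larger than $m$ form a path
from $x^{c,m}$ to $y^{c,m}$ on $p-1$ pegs. By Theorem 3(iii),
$$ d_p(x,y)\ge\tfrac14\Phi_p(m)+d_{p-1}(x^{c,m},y^{c,m}), $$
which by induction is at least $\frac14D_p(x,y)$. \qed

\subsubsection*{5.2. Is there a finite-state machine for more than
three pegs?}

Consider the decision problem of \cite{romik} with $p$ pegs. The input
is the word $(x_n,y_n)\ldots(x_1,y_1)$, with $x_n\ne y_n$, and the
question is whether some shortest path from $x$ to $y$ moves the
largest disc exactly once.

\paragraph{Theorem 5.} Let $p\ge3$. The decision problem can be solved
by a finite automaton if and only if $p=3$.

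\paragraph{Proof.} The case $p=3$ is Romik's theorem. For $p\ge4$ and
$k,m\ge1$, consider the input
$$ (0,1)\ \big[(2,2)(3,3)\cdots(p-1,p-1)\big]^k\ (1,0)^m. $$
The largest disc has to go from peg $0$ to peg $1$, and a tower of $m$
small discs from peg $1$ to peg $0$. Each of the other pegs holds $k$
middle discs, which must end where they began.

The least length of a path moving the largest disc once is
$\Phi_p(m+1)$. Indeed, given such a path, delete the middle discs, and
let the largest disc go from $1$ to $0$ instead of from $0$ to $1$.
The result transfers a tower of $m+1$ discs, so Theorem 3(i) applies.
The opposite change turns a Frame--Stewart path into a path for our
input, in which the middle discs stay in place.

If $k>\Phi_p(m+1)$, the answer is yes. A path in which the largest
disc visits a peg other than $0,1$ moves at least $k$ middle discs, so
it is not shortest. If the largest disc stays on pegs $0,1$, all its
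moves after the first can be omitted.

If $k$ is fixed and $m$ is large enough, the answer is no. Using the
$p-1\ge3$ pegs other than $1$, bring the largest disc to peg $2$ and
restore the middle discs. Transfer the small tower to peg $0$. Then,
using the pegs other than $0$, bring the largest disc to peg $1$ and
restore the middle discs again. This takes $\Phi_p(m)+K$ moves, where
$K$ depends only on $p$ and $k$. Since
$\Phi_p(m+1)-\Phi_p(m)\to\infty$, this is eventually less than
$\Phi_p(m+1)$.

Suppose that a deterministic finite automaton solves the problem.
There is an infinite set $S$ of values of $k$ for which it is in the
same state just before reading the small discs. For each $m$, it then
gives the same answer for all $k\in S$. Choose $k_0\in S$, then $m$
for which the answer for $k_0$ is no, and then $k\in S$ with
$k>\Phi_p(m+1)$. This gives a contradiction. \qed

\subsection*{6. The case of random states}

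With three pegs, the average distance is asymptotic to
$\frac{466}{885}\Phi_3(n)$. We show that for more pegs, too, it has
the order of the distance between perfect states, which is given by
\eqref{eq:growth}.

\paragraph{Theorem 6.} Fix $p\ge4$ and let $n\to\infty$. The diameter
of $H_p^n$ is at most $(3+o(1))\Phi_p(n)$. With probability tending to
$1$, two independent uniformly random states are at distance at least
$(\frac12-o(1))\Phi_p(n)$. In particular, the average distance lies
between these two bounds.

\paragraph{Proof.} Let $2^k$ be the $n$th smallest member of $W_p$.
Suppose that $m$ of the $n$ smallest members lie in the part $2W_p$ of
\eqref{eq:w}, so that $m$ is a minimizer in \eqref{eq:fs}. The
remaining ones are members of $W_{p-1}$ not exceeding $2^k$. By
\eqref{eq:growth},
$$ \Phi_{p-1}(n-m)=O(k^{p-4}2^k)=o(\Phi_p(n)),\qquad
\Phi_p(m)=(\tfrac12+o(1))\Phi_p(n). $$
The number $\lambda=\limsup E_p(n)/\Phi_p(n)$ is finite by
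\eqref{eq:gather}. From \eqref{eq:e} and \eqref{eq:gather} we get
$\lambda\le\lambda/2+1$, so $\lambda\le2$. The first four stages in
section 5.1 lead from every state to one and the same state, in at
most
$$ E_p(m)+\Phi_p(m)+2E_{p-1}(n-m)\le(\tfrac32+o(1))\Phi_p(n) $$
moves. This proves the bound on the diameter.

For the lower bound, let $r=\lfloor\sqrt k\rfloor$, and now call the
$r$ largest discs large. With probability tending to $1$, for every
ordered pair $(c,c')$ of distinct pegs there are at least two large
discs with $x_i=c$ and $y_i=c'$. Assume this, and take any path from
$x$ to $y$. Call a segment of it \emph{complete} if every peg is
involved in a move of a large disc during that segment. Each of the
$n-r$ other discs must move during a complete segment.

The whole path is complete. Let $t$ be minimal such that its first $t$
moves form a complete segment. Then some peg $c$ is involved in no
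move of a large disc before time $t$. We claim that the moves after
time $t$ also form a complete segment. Let $c'$ be any peg. Choose two
large discs that start on $c$ and end on $c'$, or, if $c'=c$, that
start on $c$ and end elsewhere. At least one of them does not move at
time $t$, so it is still on $c$ after that time. One of its later
moves must involve $c'$, which proves the claim.

Applying Theorem 3(iii) to each of the two segments, we obtain
$$ d_p(x,y)\ge\tfrac12\Phi_p(n-r)\ge\tfrac12\big(\Phi_p(n)-r2^k\big). $$
By \eqref{eq:growth}, this is $(\frac12-o(1))\Phi_p(n)$. \qed

\begin{thebibliography}{99}

\bibitem{aumann} S. Aumann, K. A. M. G\"otz, A. M. Hinz and C. Petr,
The number of moves of the largest disc in shortest paths on Hanoi
graphs. \emph{Electron. J. Combin.} 21(4) (2014), P4.38.

\bibitem{bousch} T. Bousch, La quatri\`eme tour de Hano\"\i.
\emph{Bull. Belg. Math. Soc. Simon Stevin} 21 (2014), 895--912.

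\bibitem{note} T. Bousch, A. M. Hinz, S. Klav\v zar, D. Parisse,
C. Petr and P. K. Stockmeyer, A note on the Frame--Stewart conjecture.
\emph{Discrete Math. Algorithms Appl.} 11 (2019).

\bibitem{chen} X. Chen and J. Shen, On the Frame--Stewart conjecture
about the Towers of Hanoi. \emph{SIAM J. Comput.} 33 (2004), 584--589.

\bibitem{demontis} R. Demontis, What is the least number of moves
needed to solve the $k$-peg Towers of Hanoi problem? arXiv:1203.3280.

\bibitem{frame} J. S. Frame, Solution to advanced problem 3918.
\emph{Amer. Math. Monthly} 48 (1941), 216--217.

\bibitem{grosu} C. Grosu, A new lower bound for the Towers of Hanoi
problem. \emph{Electron. J. Combin.} 23(1) (2016), P1.22.

\bibitem{hinz} A. M. Hinz, Shortest paths between regular states of
the Tower of Hanoi. \emph{Inform. Sci.} 63 (1992), 173--181.

\bibitem{holz} A. M. Hinz and C. Holz auf der Heide, An efficient
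algorithm to determine all shortest paths in Sierpi\'nski graphs.
\emph{Discrete Appl. Math.} 177 (2014), 111--120.

\bibitem{hinzschief} A. M. Hinz and A. Schief, The average distance on
the Sierpi\'nski gasket. \emph{Probab. Theory Related Fields} 87
(1990), 129--138.

\bibitem{klavzar} S. Klav\v zar, U. Milutinovi\'c and C. Petr, On the
Frame--Stewart algorithm for the multi-peg Tower of Hanoi problem.
\emph{Discrete Appl. Math.} 120 (2002), 141--157.

\bibitem{romik} D. Romik, Shortest paths in the Tower of Hanoi graph
and finite automata. \emph{SIAM J. Discrete Math.} 20 (2006),
610--622; arXiv:math/0310109.

\bibitem{seidenberg} A. Seidenberg, A simple proof of a theorem of
Erd\H os and Szekeres. \emph{J. London Math. Soc.} 34 (1959), 352.

\bibitem{stewart} B. M. Stewart, Solution to advanced problem 3918.
\emph{Amer. Math. Monthly} 48 (1941), 217--219.

\bibitem{szegedy} M. Szegedy, In how many steps the $k$ peg version of
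the Towers of Hanoi game can be solved? In \emph{STACS 99}, Lecture
Notes in Comput. Sci. 1563, Springer, 1999, 356--361.

\end{thebibliography}
\end{document}
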